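# Large-data stability of Type III Kähler–Ricci flows and of asymptotically conical expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** L. Chen proved that the Kähler–Ricci flow of a metric on an asymptotically conical expander stays uniformly comparable to the self-similar flow, provided the metric is close to the soliton at infinity, cohomologous to it, and invariant under the Reeb field. We remove all three hypotheses. More generally, near any complete immortal Kähler–Ricci flow with $|\mathrm{Rm}|\le A/t$, initial data that are $L$-bi-Lipschitz give flows that are $L^{C(n,A)}$-bi-Lipschitz for all time. We also prove that a complete Kähler–Ricci flow is determined by its initial current, with no curvature assumption. Chen's results on asymptotic profiles, universal data and breathers then extend to data of any size.

## 1. Introduction

Let $M$ be a connected complex $n$-manifold, and write $dd^c=i\partial\bar\partial$. A *flow* is a smooth family of Kähler forms solving $\partial_t\omega=-\mathrm{Ric}(\omega)$ on $M\times(0,T)$. It is *complete* if every $\omega(t)$ is complete, and *immortal* if $T=\infty$. Its *initial current* is the weak limit of $\omega(t)$ as $t\downarrow0$, if this limit exists.

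An *AC expander* $(M,g,X)$ is a complete expanding gradient Kähler–Ricci soliton, $n\ge2$, whose curvature decays quadratically with all derivatives. By [CDS, Theorem A], $M$ is a resolution of a Kähler cone with radius function $r$ and metric $g_{\mathcal C}$. Off the fibre $E$ over the vertex we have $X=r\partial_r$ and $|\nabla^k(g-g_{\mathcal C})|=O(r^{-2-k})$ at infinity. The self-similar flow is $g(t)=t\Phi_t^*g$, where $\Phi_t$ is generated by $-X/2t$ and $\Phi_1=\mathrm{id}$. Fix a zero $p$ of $X$.

### Previous results

The main theorem of Chen [C3, Theorem A] concerns Kähler metrics $g_0$ on an AC expander such that:

1. the bi-Lipschitz distance from $g_0$ to $g$ at infinity is less than a small constant;
2. the Kähler forms differ by $dd^c\psi_0$;
3. $g_0$ is $JX$-invariant;
4. $\sup_M d_g(p,\cdot)^k|(\nabla^g)^kg_0|_g<\infty$ for all $k$.

It states that the flow of $g_0$ is immortal and uniformly equivalent to $g(1+t)$, with the estimates (1.1) below. The earlier paper [C2] allows large perturbations, but needs (2), (3) and an asymptotically homogeneous potential.

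Chau and Lee [CL] proved existence for any Kähler metric uniformly equivalent to a complete one of bounded curvature. Their theorem already gives immortality here, but not bounds uniform in time. On compact manifolds, Wondo and Zhang [WZ] proved that all solutions are uniformly equivalent to a given Type III solution.

### New results

**Theorem A.** *Let $(M,g,X)$ be an AC expander, let $L\ge1$, and let $g_0$ be any smooth Kähler metric with $L^{-1}g\le g_0\le Lg$.*

*(a) There is a complete flow $\tilde g$, smooth on $M\times[0,\infty)$, with $\tilde g(0)=g_0$. Every complete flow starting from $g_0$ is a restriction of it.*

*(b) With $C$ depending only on $n$ and $\sup|\mathrm{Rm}(g)|$,*
$$L^{-C}g(1+t)\le\tilde g(t)\le L^Cg(1+t)\qquad\text{for all }t\ge0.$$
*Moreover $\sup t|\mathrm{Rm}(\tilde g(t))|<\infty$.*

*(c) If $g_0$ satisfies (4), then for every $k$,*
$$\sup_{M\times[0,\infty)}\big(\sqrt{1+t}+d_{g(1+t)}(p,\cdot)\big)^k\,\big|(\nabla^{g(1+t)})^k\tilde g(t)\big|_{g(1+t)}<\infty.\tag{1.1}$$

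So (1), (2) and (3) are unnecessary, and (4) is needed only for (1.1). The remaining hypotheses cannot be weakened, since they follow from the conclusions at $t=0$.

Theorem A comes from a result that uses neither the soliton equation nor the cone. For a closed positive $(1,1)$-current $\theta$, let $\mathcal K_L(\theta)$ be the set of closed real $(1,1)$-currents $\eta$ with $L^{-1}\theta\le\eta\le L\theta$. It is compact and metrizable in the weak topology. Spaces of flows carry the $C^\infty_{\rm loc}(M\times(0,\infty))$ topology.

**Theorem B.** *Let $\omega(t)$ be a complete immortal flow with $|\mathrm{Rm}|\le A/t$. Then it has an initial current $\theta$, and the following hold for every $L\geq 1$.*

*(a) Every complete flow $\tilde\omega$ with initial current in $\mathcal K_L(\theta)$ satisfies*
$$L^{-C}\omega(t)\le\tilde\omega(t)\le L^C\omega(t),\qquad C=C(n,A).$$

*(b) If $\omega(1)$ has positive injectivity radius, then every $\eta\in\mathcal K_L(\theta)$ is the initial current of a unique complete immortal flow $\mathsf F(\eta)$. The map $\mathsf F$ is a homeomorphism from $\mathcal K_L(\theta)$ onto its image.*

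One cannot take $C=1$. On an expander, the flow $Lg(t/L)$ equals $L^{1+\mu}g(t)$ on an eigenvector of $\mathrm{Ric}(g)(p)$ with eigenvalue $\mu$, and $\mu>0$ on Cao's positively curved expanders.

**Theorem C.** *Let $Z\subsetneq M$ be an analytic subset, possibly empty. If two complete flows on $M\times(0,T)$ converge weakly on $M\setminus Z$ to the same current as $t\downarrow0$, then they are equal.*

In particular, the self-similar flow of an AC expander is the only complete flow on $M$ coming out of its cone. Chen [C1] proved this assuming curvature bounds, $JX$-invariance and $dd^c$-exactness. The Riemannian analogue is false [DOS].

For $n=1$, uniqueness is due to Topping and Topping–Yin [T, TY]. Strong uniqueness theorems for smooth initial metrics were obtained recently in [U1, U2], and Theorem C overlaps with them in that case. Singular data are treated under curvature assumptions in [U3]. To my knowledge Theorem C is new for general initial currents when $n\ge2$.

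On an AC expander, put $D_\lambda=\lambda\Phi_\lambda^*$ on functions and currents, and $(\mathcal D_\lambda\tilde\omega)(t)=D_\lambda(\tilde\omega(t/\lambda))$ on flows. A *$\lambda$-breather* is a flow fixed by $\mathcal D_\lambda$, where $\lambda>1$. Call it *trivial* if some smooth vector field $Y$, not necessarily holomorphic or gradient, satisfies
$$\tilde g(t)+t\,\mathrm{Ric}(\tilde g(t))=\tfrac12\mathcal L_Y\tilde g(t)\quad\text{for all }t>0.\tag{1.2}$$

Write $\mathcal K_L=\mathcal K_L(\omega_{\mathcal C})$, extending forms by zero across $E$. Let $\mathcal P_L$ be the closure of the set of forms $\omega_{\mathcal C}+dd^cu\in\mathcal K_L$ with $u$ smooth off $E$ and $\sup(r^{-2}|u|+r^{-1}|du|)<\infty$. It contains every Kähler cone metric in $\mathcal K_L$ with radial field $X$.

**Theorem D.** *Let $(M,g,X)$ be an AC expander.*

*(a) The flows uniformly equivalent to $g(t)$ on $M\times(0,\infty)$ are exactly the flows $\mathsf F(\eta)$ with $\eta\in\bigcup_L\mathcal K_L$. Moreover $\mathsf F\circ D_\lambda=\mathcal D_\lambda\circ\mathsf F$. In particular, the $\lambda$-breathers among them correspond bijectively to the solutions of $D_\lambda\eta=\eta$.*

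*(b) Let $g_0$ be as in Theorem A and let $\lambda_j\to0$. Then $\mathcal D_{\lambda_j}\tilde\omega$ converges if and only if $D_{\lambda_j}\omega_0$ converges weakly on $M\setminus E$. If the latter limit is $\eta$, the former is $\mathsf F(\eta)$.*

*(c) For every $L>1$ there is a smooth Kähler metric $g_0$, with $L^{-1}g\le g_0\le Lg$, for which the set of all these limit flows is exactly $\mathsf F(\mathcal P_L)$.*

*(d) For every $L>1$, dilation is topologically mixing on $\mathsf F(\mathcal P_L)$, and nontrivial breathers are dense in it. Nontrivial $\lambda$-breathers exist for every $\lambda>1$.*

For example, if $|g_0-g|_g\to0$ at infinity, at any rate, then the rescaled flow converges to the soliton flow. The corresponding results of [C3] are for small, smooth, $JX$-invariant data.

The proof of Theorem B traps the potential of $\tilde\omega$ between those of two rescalings of $\omega$. In the compact case this scaling idea is that of [WZ]. Here it rests on a comparison principle for arbitrary complete flows, Proposition 3.

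## 2. Preliminaries

We write $\Delta=\mathrm{tr}_\omega dd^c$, $\Box=\partial_t-\Delta$ and $R=\mathrm{tr}_\omega\mathrm{Ric}$. The norm $|\mathrm{Rm}|$ is normalized to bound the bisectional curvatures and the Ricci eigenvalues. The ball of radius $s$ in $\mathbb C^n$ is $B_s$. We use three standard results.

**(S1)** [Shi] A complete Kähler metric of bounded curvature has a complete flow, which continues while the curvature stays bounded. On a complete flow, $|\mathrm{Rm}|\le A/t$ implies $|\nabla^k\mathrm{Rm}|\le C(n,A,k)t^{-1-k/2}$.

**(S2)** (Tian–Yau; see [WY, Theorem 9].) Suppose a complete Kähler metric has all $|\nabla^k\mathrm{Rm}|$ bounded. Then every point is the image of $0$ under a local biholomorphism $B_4\to M$ in which the metric is uniformly equivalent to the Euclidean one and has bounded derivatives. The constants depend only on $n$ and the curvature bounds. If the injectivity radius is positive, these maps can be taken injective, with constants depending also on that radius.

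**(S3)** [SW] A flow on $B_2\times(0,1]$ that is $K$-bi-Lipschitz to the Euclidean metric satisfies $|\partial^kg|\le C(n,K,k)t^{-k/2}$ on $B_{3/2}$.

Consequently, if $\omega$ is as in Theorem B and $K^{-1}\omega\le\tilde\omega\le K\omega$ on $M\times[t/2,t]$, then at time $t$
$$|(\nabla^\omega)^k\tilde\omega|_\omega\le C(n,A,K,k)\,t^{-k/2},\qquad|\mathrm{Rm}(\tilde\omega)|\le C(n,A,K)/t.\tag{2.1}$$

Let $H$ be upper semicontinuous (usc) with values in $[-\infty,\infty)$. The inequality $\Box H\le f$ is meant in the viscosity sense: $\Box\psi\le f$ at $(x_0,t_0)$ whenever $\psi$ is smooth and $H-\psi$ has a finite local maximum there relative to $\{t\le t_0\}$. The next lemma uses the localization method of B.-L. Chen [Ch].

**Lemma 1.** *Let $\omega$ be a complete flow, let $0\le a<b<T$, and let $H$ be usc on $M\times(a,b]$. Let $c,\alpha,\beta,\gamma$ be positive constants.*

*(i) If $\Box H\le0$ and $H$ is bounded above, then $\sup_MH(\cdot,t)$ is nonincreasing.*

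*(ii) If $\Box H\le-cH^2$ wherever $H>0$, then $H\le 1/(c(t-a))$.*

*(iii) If $\Box H\le\alpha-\beta e^{H/(\gamma(t-a))}$, then $H\le C(\alpha,\beta,\gamma)(t-a)$.*

*Proof.* Fix $a'\in(a,b)$ and let $d(x,t)$ be the $\omega(t)$-distance to a fixed point. Closed balls at each time are compact, and on such a ball the metrics at nearby times are almost equal. Hence $d$ is continuous and proper on $M\times[a',b]$.

In particular, the Ricci curvature is bounded on $\{d\le1\}$. By [P, Lemma 8.3(a)], $\Box d\ge-C$ on $\{d>1\}$, in the sense of smooth upper support functions. Choose a smooth $\zeta\ge0$, constant on $[0,2]$, with $0\le\zeta'\le1$ and $\zeta'=1$ on $[3,\infty)$. For large $C'$, the proper function $\rho=\zeta(d)+C't$ satisfies $\Box\rho\ge1$ and $|\partial\rho|^2\le1$ in the same sense.

(i) The maximum of $H-\varepsilon\rho$ on $M\times[a',b]$ is attained, and it can only be attained at $t=a'$. Let $\varepsilon\to0$.

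(ii) On $\{\rho<N,\ t>a'\}$, the function
$$\psi=\frac1{c(t-a')}+\frac6{c(N-\rho)^2}$$
satisfies $\Box\psi\ge-c\psi^2$ and blows up at the parabolic boundary. A positive maximum of $H-\psi$ would give $\psi^2\ge H^2$, which is impossible. So $H\le\psi$. Let $N\to\infty$ and $a'\downarrow a$.

(iii) Translate and rescale, scaling $H$ like time, so that $a=0$ and the time considered is $1$. Choose $m>0$ with $\beta e^{y/\gamma}-\alpha\ge(y-m)^2$ for all $y\ge m$. Then (ii), applied to $H-m$ on $(0,1]$, gives $H(\cdot,1)\le m+1$. ∎

Since $\Box R\ge R^2/n$, part (ii) recovers the estimate of [Ch] for complete flows:
$$R\ge-n/t.\tag{2.2}$$

**Lemma 2.** *Suppose a complete flow converges weakly as $t\downarrow0$ outside a proper analytic subset $Z$. Then it has an initial current $\theta$ on $M$, and $\theta$ has no mass on $Z$.*

*On each small coordinate ball, $\omega=dd^cu$ with $\dot u=\log\det g$, and $\dot u\ge n\log t-C$ for small $t$. As $t\downarrow0$, $u(t)$ converges pointwise and in $L^1_{\rm loc}$ to a plurisubharmonic (psh) potential $u(0)$ of $\theta$.*

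*Proof.* Choose a potential at one positive time and integrate $\dot u=\log\det g$. By (2.2), $\ddot u=-R\le n/t$, which gives the lower bound for $\dot u$. Therefore $u(t)+\int_0^t(C-n\log s)\,ds$ decreases, as $t\downarrow0$, to a function $u(0)$ that is psh or identically $-\infty$.

On a small ball away from $Z$, the mass of $\omega(t)$ stays bounded. By the arithmetic–geometric mean inequality (AM–GM) and Jensen's inequality, the average of $\dot u$ on that ball is bounded above. So $u(0)\not\equiv-\infty$, and $\omega(t)\to\theta:=dd^cu(0)$ on the whole chart.

The masses of $\omega(t)$ are now locally bounded near every point $x$. Lelong's monotonicity formula bounds the average of $\sum_jg_{j\bar j}$ on $B(x,s)$ by $Cs^{-2}$. As before, the average of $\dot u$ is then at most $2n\log(1/s)+C$.

Hence, for every small $t$, the average of $u(0)$ on $B(x,s)$ is at least $2nt\log s-C_t$. All Lelong numbers of $\theta$ therefore vanish (compare [DL]). By the Skoda–El Mir and support theorems [De, Chapter III], $\mathbf 1_Z\theta$ is a nonnegative combination of currents of integration along divisors. It must be zero. ∎

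If $|R|\le C/t$, then $u(t)$ converges locally uniformly as $t\downarrow 0$, and $u(0)=u(t)-t\dot u(t)+\int_0^ts\ddot u\,ds$. So the initial current exists, and for every $t$
$$\theta=\omega(t)+t\,\mathrm{Ric}(\omega(t))+dd^cw_t,\qquad w_t=-\int_0^tsR\,ds,\quad|w_t|\le Ct.\tag{2.3}$$
In particular $\theta$ has continuous local potentials. Dominated convergence in (2.3) gives:

**(2.4)** *If flows with a common bound $|R|\le C/t$ converge in $C^\infty_{\rm loc}$ to a flow, then their initial currents converge weakly to its initial current.*

## 3. Comparison and uniqueness

**Proposition 3.** *Let $\omega_1,\omega_2$ be complete flows on $M\times(0,T)$ whose initial currents satisfy $\theta_1\le\theta_2+dd^cw$, with $w$ bounded and continuous. Then*
$$F(x,t):=\int_0^t\log\frac{\omega_1^n}{\omega_2^n}(x,s)\,ds\le\operatorname{osc}w$$
*at every $x$ where the local potentials of $\theta_1$ and $\theta_2$ are finite.*

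We would like to apply Lemma 1(iii), but this needs an upper bound for the scalar curvature of $\omega_1$. To avoid it, we replace the potential of $\omega_1$ by time averages that are piecewise affine in $t$.

*Proof.* Throughout, $\Box$ and $\Delta$ refer to $\omega_2$. Take local potentials $u_i$ from Lemma 2. Let $q$ be the psh function equal almost everywhere to $u_2(0)-u_1(0)+w$. Taking limits of ball averages shows that $u_1(0)+q=u_2(0)+w$ everywhere.

**Step 1: averaging.** Fix a small $h>0$. Put $t_0=0$ and $\nu_0=\delta_0$. For $k\ge1$ with $kh<T$, let $\nu_k$ be the uniform probability measure on $[(k-1)h,kh]$, with mean $t_k=(k-\frac12)h$. The functions $W_k=\int u_1(s)\,d\nu_k(s)$ are psh.

On $[a,b]=[t_k,t_{k+1}]$, put $\sigma=(t-a)/(b-a)$ and
$$G(\cdot,t)=(1-\sigma)W_k+\sigma W_{k+1}+q-u_2(t),\qquad G(\cdot,0)=w.$$
This function is globally defined. Indeed, a change of chart and potentials replaces $u_i$ by $u_i+f_i+tf$ and $q$ by $q+f_2-f_1$, with $f_i,f$ pluriharmonic. These terms cancel because $(1-\sigma)\nu_k+\sigma\nu_{k+1}$ has mean $t$.

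Define the probability density
$$m(s)=\frac{(\nu_{k+1}-\nu_k)((s,\infty))}{b-a},\qquad s\ge0.$$
For $k\ge1$ it is the hat function of height $1/h$ on $[(k-1)h,(k+1)h]$. For $k=0$ it is $\frac2h(1-\frac sh)$ on $[0,h]$. In both cases $m\,ds\le2(\nu_k+\nu_{k+1})$, so
$$(1-\sigma)\nu_k+\sigma\nu_{k+1}\ge c(t)\,m\,ds,\qquad c(t):=\tfrac12\sigma(1-\sigma).\tag{3.1}$$

The function $G$ is usc on $M\times(a,b)$. It is finite there exactly when $W_k(x)$, $W_{k+1}(x)$ and $q(x)$ are finite, which holds for almost every $x$. For such $x$, the function $G(x,\cdot)$ is continuous on $[a,b]$, and on $(a,b)$
$$\dot G=\int m(s)\log\frac{\omega_1(s)^n}{\omega_2(t)^n}\,ds,\qquad\ddot G=R(\omega_2).\tag{3.2}$$
The first identity follows from Tonelli's theorem, since $\dot u_1$ has an integrable lower bound.

**Step 2: a differential inequality.** Suppose $G-\psi$ has a finite local maximum at $(x,t)$ relative to earlier times. Then $\dot\psi\le\dot G$ there. By (3.1), the function $G+u_2(t)-c\int_\varepsilon^\infty m\,u_1\,ds$ is psh for every $\varepsilon>0$. So at $x$,
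$$\omega_2(t)+dd^c\psi\ge c\int_\varepsilon^\infty m(s)\,\omega_1(s)\,ds.$$
Take the trace and let $\varepsilon\to0$. AM–GM, Jensen's inequality and (3.2) give $n+\Delta\psi\ge nc\,e^{\dot G/n}$.

Assume inductively that $\mu=\sup_MG(\cdot,a)<\infty$, and put
$$H=G-\mu+n\int_a^t\log c(s)\,ds.$$
We have shown that
$$\Box H\le\dot H+n-ne^{\dot H/n}\le\min\Big\{0,\ n-\frac n2e^{\dot H/n}\Big\}.\tag{3.3}$$

**Step 3: one time step.** By (2.2) and (3.2),
$$\ddot H\ge-\frac nt+\frac n{t-a}-\frac n{b-t}\ge-\frac n{b-t}.$$
Fix $b'\in(a,b)$. Since $H(x,a)\le0$, it follows that $H\le(t-a)(\dot H+C)$ on $M\times(a,b']$ wherever $H$ is finite, with $C$ independent of $x$.

By (3.3) and Lemma 1(iii), $H\le C'(t-a)$ on $M\times(a,b']$. By (3.3) and Lemma 1(i), this improves to $H\le0$. Let $b'\uparrow b$ and use $\int_0^1\log\frac2{\sigma(1-\sigma)}\,d\sigma=2+\log2<3$. We obtain
$$G(\cdot,b)\le\mu+3n(b-a)$$
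almost everywhere. It then holds everywhere, because $G(\cdot,b)$ is locally the sum of a psh function and a smooth one. By induction, $G(\cdot,t_k)\le\sup w+3nt_k$.

**Step 4: removing the error.** Fix $t$, take $h=t/(k-\frac12)$, and let $k\to\infty$. This gives
$$G_*:=u_1(t)+q-u_2(t)\le\sup w+3nt.$$
Since $q$ is psh, AM–GM gives
$$\Box G_*\le\log\frac{\omega_1^n}{\omega_2^n}+n-\mathrm{tr}_{\omega_2}\omega_1\le0.\tag{3.4}$$
By Lemma 1(i), $G_*(\cdot,t)\le\sup w+3ns$ for all $0<s<t$. Thus $G_*\le\sup w$. Finally, $G_*=F+w$ at the points in the statement. ∎

**Proof of Theorem C.** By Lemma 2, both flows have initial currents on $M$ with no mass on $Z$. These currents therefore agree. Proposition 3, applied in both directions with $w=0$, gives $F(x,\cdot)\equiv0$ for almost every $x$. Hence $\omega_1^n=\omega_2^n$, and the Ricci forms agree. So $\omega_1-\omega_2$ is independent of $t$. It tends weakly to $0$, so it vanishes. ∎

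## 4. Proof of Theorem B(a)

Let $\omega$ be as in Theorem B. Its initial current $\theta$ exists by (2.3). In this section $C$ depends only on $n$ and $A$. The error term $w$ below will be needed for existence.

**Lemma 4.** *Let $\tilde\omega$ be a complete flow whose initial current satisfies*
$$L^{-1}\theta\le\eta\le L\theta+dd^cw,$$
*with $w$ bounded and continuous. Then*
$$\Big|\int_0^t\log\frac{\tilde\omega^n}{\omega^n}\,ds\Big|\le Ct\log L+\operatorname{osc}w.\tag{4.1}$$
*Moreover, $(2L)^{-C}\omega\le\tilde\omega\le(2L)^C\omega$ whenever $t\ge\operatorname{osc}w$.*

*Proof.* The positive currents $\eta$ and $L\theta+dd^cw-\eta$ have usc local potentials whose sum is continuous. So $\eta$ has continuous local potentials.

The flows $\omega_\pm(t)=L^{\pm1}\omega(L^{\mp1}t)$ have initial currents $L^{\pm1}\theta$ and satisfy $|\mathrm{Rm}|\le A/t$. Integrating the Ricci bound gives
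$$L^{-(A+1)}\omega\le\omega_\pm\le L^{A+1}\omega.\tag{4.2}$$
Define the continuous functions
$$F_-=\int_0^t\log\frac{\omega_-^n}{\tilde\omega^n}\,ds,\qquad F_+=\int_0^t\log\frac{\tilde\omega^n}{\omega_+^n}\,ds.$$
Proposition 3 gives $F_-\le0$ and $F_+\le\operatorname{osc}w$. By (4.2), $F_-+F_+\ge-\Lambda t$, where $\Lambda=2n(A+1)\log L$. Hence
$$-\Lambda t-\operatorname{osc}w\le F_-\le0,\qquad-\Lambda t\le F_+\le\operatorname{osc}w.\tag{4.3}$$
Together with (4.2), this proves (4.1).

Let $S=\mathrm{tr}_{\tilde\omega}\omega_-$, and let $\Box$ refer to $\tilde\omega$. By (3.4),
$$\Box F_-\le n\log(S/n)+n-S\le n-S/2.$$
The parabolic Schwarz lemma computation [SoW], including the time derivative of $\omega_-$, gives
$$\Box\log S\le\frac{\tilde g^{i\bar j}\tilde g^{k\bar l}R_{i\bar jk\bar l}(\omega_-)-\mathrm{tr}_{\tilde\omega}\mathrm{Ric}(\omega_-)}S\le\frac At(S+1).$$
Put $H=t\log S+(2A+4)F_-$. Using $\log S\le S$ and then $F_-\le0$, we get
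$$\Box H\le C-S\le C-e^{H/t}.$$
Lemma 1(iii) gives $H\le Ct$. By (4.3), $\log S\le C(1+\Lambda)$ for $t\ge\operatorname{osc}w$.

Next, $\ddot F_-=R(\tilde\omega)-R(\omega_-)\ge-n(1+A)/t$. Integrating twice gives $F_-\le t\dot F_-+n(1+A)t$. So for $t\ge\operatorname{osc}w$,
$$\log\frac{\tilde\omega^n}{\omega_-^n}=-\dot F_-\le\Lambda+1+n(1+A).$$
Thus the eigenvalues of $\tilde\omega$ relative to $\omega_-$ are at least $(2L)^{-C}$, and their product is at most $(2L)^C$. With (4.2), this proves the lemma. ∎

Taking $w=0$ proves Theorem B(a) for $L\ge2$.

Now let $L\le2$. Put $\delta=\log L$, $\xi=\tilde\omega-\omega$ and $N=\sup_{M\times(0,T)}|\xi|_\omega$. By Lemma 4 the two flows are $C$-bi-Lipschitz, so $N$ is finite and it suffices to prove $N\le C\delta$.

Fix a space-time point, rescale its time to $1$, and work in a chart from (S2) centred at it. By (S3), both flows have bounded derivatives on $B_1\times[\frac34,1]$. Both solve
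$$\partial_tg_{i\bar j}=g^{k\bar l}\partial_k\partial_{\bar l}g_{i\bar j}+g^{-1}*g^{-1}*\partial g*\bar\partial g.$$
So $\xi$ solves a homogeneous linear uniformly parabolic system, with scalar principal part and smoothly bounded coefficients. Interior estimates give $|\partial\xi|\le CN$ on $B_{1/2}$ at time $1$.

As currents, $dd^cF_-\ge\omega_--\tilde\omega$ and $dd^cF_+\ge\tilde\omega-\omega_+$. By (4.2) and (4.3), at time $1$,
$$-C\delta\,\omega-dd^cF_-\le\xi\le C\delta\,\omega+dd^cF_+,\qquad|F_\pm|\le C\delta.$$
Convolving with a nonnegative mollifier of radius $s\le\frac12$ gives
$$|\xi(0,1)|_\omega\le CsN+C\delta s^{-2}.$$
Fix $s=s(n,A)$ with $Cs\le\frac12$, and take the supremum over all space-time points. This gives $N\le C\delta$. ∎

## 5. Proof of Theorem B(b)

Put $\gamma=\omega(1)$. We need a uniform version of Richberg's regularization.

**Lemma 5.** *Let $P$ be a closed current with $0\le P\le L\theta$. For every $\delta>0$ there is a continuous function $v$ with $|v|\le\delta$ such that $P+dd^cv$ is smooth, is bounded together with all its $\gamma$-covariant derivatives, and satisfies $P+dd^cv\ge-\delta\gamma$.*

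*Proof.* Using (S2) and a maximal separated net, choose uniform charts $z_j:U_j\to B_4$ of bounded overlap such that the sets $\{|z_j|<1\}$ cover $M$. Write $P=dd^cp_j$ on $U_j$. As in Lemma 4, $p_j$ is continuous. For a radial mollifier $\chi_\varepsilon$, put $v_j=p_j*\chi_\varepsilon-p_j$ on $B_3$.

By (2.3), $\theta$ has a potential $f_j=w_1+b_j$ with $dd^cb_j$ uniformly bounded. By (S1), $w_1$ is a uniform limit of Lipschitz functions, so it is uniformly continuous. Both $p_j$ and $Lf_j-p_j$ are psh. Hence, for small $\varepsilon$ independent of $j$,
$$0\le v_j\le L(f_j*\chi_\varepsilon-f_j)\le\delta.$$

By (2.3), the mass of $P$ on $\{|z_j|<7/2\}$ is bounded uniformly in $j$. So the smooth nonnegative forms $P_j=P+dd^cv_j$ have uniformly bounded derivatives. Since $dd^c(v_j-v_k)=P_j-P_k$, elliptic estimates bound all derivatives of $v_j-v_k$ on $\{|z_j|<2\}\cap\{|z_k|<2\}$.

Let $v(x)$ be the regularized maximum [De, Lemma I.5.18], with parameter $\delta$, of the numbers
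$$v_j(x)+2\delta(1-|z_j(x)|^2),\qquad|z_j(x)|<2.$$
Some entry is always nonnegative, while the $j$-th entry is below $-4\delta$ near $|z_j|=2$ and has no effect there. The regularized maximum is smooth, convex and nondecreasing, and it commutes with adding a common number to all entries. Therefore $0\le v\le4\delta$ and $P+dd^cv\ge-C\delta\gamma$. On $\{|z_k|<1\}$, the form $P+dd^cv=P_k+dd^c(v-v_k)$ is smooth with uniformly bounded derivatives. Finally, replace $\delta$ by a small multiple of itself. ∎

**Existence.** Let $\eta\in\mathcal K_L(\theta)$, $P=\eta-L^{-1}\theta$ and $s\in(0,1)$. Apply Lemma 5 with $\delta\le s$ so small that $\delta\gamma\le\omega(s)/(2L)$. Put
$$\eta_s=L^{-1}\omega(s)+P+dd^cv.$$
This is a complete Kähler metric of bounded curvature, uniformly equivalent to $\omega(s)$. As $s\to0$, $\eta_s\to\eta$ weakly.

Let $\tilde\omega_s$ be Shi's flow from $\eta_s$. Apply Lemma 4 with reference flow $\omega(s+\cdot)$, with $w=0$, and with a bi-Lipschitz constant depending on $s$. By (2.1), the curvature cannot blow up in finite time. So $\tilde\omega_s$ is immortal.

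For bounds independent of $s$, note that (2.3) gives $\theta\le(1+A)\omega(s)+dd^cw_s$. With $L'=L(2+A)$, it follows that
$$L'^{-1}\omega(s)\le\eta_s\le L'\omega(s)+dd^c(v+Lw_s),\qquad\operatorname{osc}(v+Lw_s)\le Cs.$$
Here and below $C$ is independent of $s$. By Lemma 4, $\tilde\omega_s(t)$ and $\omega(s+t)$ are $C$-bi-Lipschitz for $t\ge Cs$. By (2.1), a subsequence converges as $s\to0$ to a complete immortal flow $\tilde\omega$.

By (4.1),
$$\tilde\omega_s(t)-\omega(s+t)=\eta_s-\omega(s)+dd^c\varphi_s,\qquad|\varphi_s|\le C(t+s).$$
Pair this with a test form, let $s\to0$, and then let $t\to0$. This shows that $\tilde\omega$ has initial current $\eta$.

**Uniqueness and continuity.** Uniqueness is Theorem C. Suppose $\eta_j\to\eta$ in $\mathcal K_L(\theta)$. By part (a) and (2.1), the sequence $\mathsf F(\eta_j)$ is precompact and its limit points are complete flows. By (2.4) and Theorem C, each limit point is $\mathsf F(\eta)$. So $\mathsf F$ is a continuous injection on a compact space, and hence a homeomorphism onto its image. ∎

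## 6. Proof of Theorem A

**Lemma 6.** *Let $\tilde\omega$ be a flow on $B_2\times(0,1]$ that is $K$-bi-Lipschitz to the Euclidean metric. Suppose its initial current $\eta$ is smooth, with $\|\eta\|_{C^j}\le b_j$ for all $j$. Then $\tilde\omega$ extends smoothly to $B_{1/2}\times[0,1]$, with $C^k$ bounds depending only on $n,k,K$ and $(b_j)$.*

*Proof.* Put $\varphi=\int_0^t\log\det\tilde g\,ds$. Then $|\varphi|\le Ct$ and $\tilde\omega=\eta+dd^c\varphi$. By (S3) and elliptic estimates, $\|\varphi(t)\|_{C^k(B_1)}\le C_kt^{-k/2}$.

Given $N\ge2$, determine the smooth coefficients of $\varphi_N=\sum_{j=1}^Nt^ja_j(z)$ recursively so that
$$\dot\varphi_N=\log\det(\eta+dd^c\varphi_N)+O(t^N)$$
on a short interval $[0,t_N]$ of controlled length. Then $y=\varphi-\varphi_N$ satisfies $|\dot y-a^{i\bar j}y_{i\bar j}|\le Ct^N$, with $a^{i\bar j}$ uniformly elliptic. Also $y\to0$ uniformly as $t\to0$.

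For $z_0\in B_{3/4}$ and large $\Lambda$, the function $(|z-z_0|^2+\Lambda t)^N$ is a supersolution of this operator. The maximum principle on $B_1\times[0,t_N]$ gives
$$|y|\le C'(|z-z_0|^2+\Lambda t)^N+Ct^{N+1}.$$
Taking $z=z_0$ gives $|y|\le Ct^N$ on $B_{3/4}$. Interpolating between $C^0$ and $C^{2k}$ gives $\|y(t)\|_{C^k(B_{3/4})}\le Ct^{(N-k)/2}$. Since $N$ is arbitrary, all spatial derivatives extend to $t=0$ with the stated bounds. Time derivatives are controlled by the equation. ∎

The flow $g(1+t)$ satisfies $|\mathrm{Rm}|\le A/t$ with $A=\sup|\mathrm{Rm}(g)|$. Its injectivity radius is positive because $g$ is asymptotically conical. Parts (a) and (b) of Theorem A now follow from Theorems B and C, estimate (2.1), and Lemma 6.

For (c), rescaling the inequality $d_g(p,\cdot)\le C(1+r)$ gives $d_{g(1+t)}(p,\cdot)\le C(\sqrt{1+t}+r)$. On the region $r^2\le4(1+t)$, estimate (1.1) follows from (2.1) when $t\ge1$, and from compactness when $t\le1$.

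Suppose instead that $r(x)^2>4(1+t)$, and put $\lambda=r(x)^{-2}$. On the annulus $\{\frac12\le r\le2\}$, the metrics $g(s)$, $0\le s\le2$, form a smoothly bounded and uniformly positive family, with $g(0)=g_{\mathcal C}$. The flow $\mathcal D_\lambda\tilde g$ is $L^C$-bi-Lipschitz to $g(\lambda+\cdot)$. By (4), its initial metric has derivative bounds on the annulus that are independent of $\lambda$. Lemma 6 bounds all its derivatives on $\{r=1\}$ at time $\lambda t\le1$. Scaling back gives $|(\nabla^{g(1+t)})^k\tilde g|(x,t)\le C_kr(x)^{-k}$, which proves (1.1). ∎

## 7. Proof of Theorem D

By Lemma 2, the initial current of the self-similar flow $\omega(t)$ is $\omega_{\mathcal C}$ extended by zero. So elements of $\mathcal K_L$ have no mass on $E$. By compactness, convergence in $\mathcal K_L$ can therefore be tested on $M\setminus E$.

**(a)** By Theorem B, each $\mathsf F(\eta)$ is uniformly equivalent to $\omega(t)$. Conversely, a flow that is $K$-bi-Lipschitz to $\omega(t)$ has an initial current, by (2.1) and (2.3). This current $\eta$ lies in $\mathcal K_K$, and the flow equals $\mathsf F(\eta)$ by Theorem C. The flows $\mathcal D_\lambda\mathsf F(\eta)$ and $\mathsf F(D_\lambda\eta)$ have the same initial current, so they agree.

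**(b)** We have
$$L^{-1}\omega(\lambda)\le D_\lambda\omega_0\le L\omega(\lambda),\qquad L^{-C}\omega(\lambda+t)\le\mathcal D_\lambda\tilde\omega(t)\le L^C\omega(\lambda+t).$$
So both sequences are precompact, and the limit points of the first lie in $\mathcal K_L$. Along any subsequence where both converge, (2.4) and Theorem C show that the limits are $\eta$ and $\mathsf F(\eta)$ for some $\eta$. Since $\mathsf F$ is injective, (b) follows.

**A dense subset of $\mathcal P_L$.** Let $L>1$. Let $\mathcal Q$ be the set of $v\in C_c^\infty(M\setminus E)$ such that $\eta_v:=\omega_{\mathcal C}+dd^cv$ satisfies $L^{-1}\omega_{\mathcal C}<\eta_v<L\omega_{\mathcal C}$ off $E$. We claim that the forms $\eta_v$ are dense in $\mathcal P_L$.

Take $\eta=\omega_{\mathcal C}+dd^cu$ as in the definition of $\mathcal P_L$, and a cutoff $\chi\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ near $0$. Put $s=(1-\varepsilon)\chi(N^{-1}\log r)$ and $v=su$. Then
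$$\eta_v=(1-s)\omega_{\mathcal C}+s\eta+O(1/N),$$
with the error measured by $\omega_{\mathcal C}$. So $v\in\mathcal Q$ for large $N$. Letting $N\to\infty$ and then $\varepsilon\to0$ proves the claim.

The operator $D_\lambda$ preserves $\mathcal Q$ and multiplies the radii of supports by $\sqrt\lambda$. A finite sum of elements of $\mathcal Q$ with disjoint supports again lies in $\mathcal Q$.

**(c)** As in [C3], we place profiles on widely separated annuli. Choose $v_j\in\mathcal Q$ so that each member of a countable dense family of forms $\eta_v$ occurs infinitely often. Put
$$\omega_0=\omega(1)+dd^c\sum_jD_{\mu_j}v_j.$$
Choose $\mu_j\to\infty$ inductively, so fast that:

- the summands have disjoint supports, which leave every compact set;
- $L^{-1}\omega(1)\le\omega_0\le L\omega(1)$;
- $D_{\mu_k/\mu_j}v_k=0$ on $\{1/j\le r\le j\}$ whenever $k\ne j$.

The second condition can be met because the inequalities defining $\mathcal Q$ are strict and $|g-g_{\mathcal C}|\to0$ at infinity.

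On $\{1/j<r<j\}$ we have $D_{1/\mu_j}\omega_0=\omega(1/\mu_j)+dd^cv_j$. So the set of limit points of $D_\lambda\omega_0$ as $\lambda\to0$, which is closed, contains $\mathcal P_L$. Conversely, $D_\lambda\omega_0-\omega(\lambda)+\omega_{\mathcal C}\in\mathcal P_L$ for every $\lambda$, so all limit points lie in $\mathcal P_L$. Now apply (b).

**(d)** By (a) and Theorem B(b), we may work with initial currents. Given $v,v'\in\mathcal Q$, put $\zeta_\lambda=\omega_{\mathcal C}+dd^c(v+D_\lambda v')$. For all large $\lambda$ this form lies in $\mathcal P_L$. As $\lambda\to\infty$, we have $\zeta_\lambda\to\eta_v$ and $D_{1/\lambda}\zeta_\lambda\to\eta_{v'}$. This is topological mixing.

Next, take a chart centred at a point off $E$, with $\eta_v$ Euclidean at the origin. Add $\varepsilon^3\beta(z/\varepsilon)$ to $v$, where $0\ne\beta\in C_c^\infty(B_1)$. The metric changes by $O(\varepsilon)$, so the new $v$ is still in $\mathcal Q$ for small $\varepsilon$. On $B_\varepsilon$ the new scalar curvature is
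$$-\varepsilon^{-1}(\Delta_{\rm Euc}^2\beta)(z/\varepsilon)+O(1).$$
Since $\Delta_{\rm Euc}^2\beta\not\equiv0$, for small $\varepsilon$ the scalar curvature has a nonzero extremum inside $B_\varepsilon$.

For this modified $v$, put
$$\eta=\omega_{\mathcal C}+dd^c\sum_{k\in\mathbb Z}D_{\lambda^k}v.$$
For large $\lambda$ the supports are disjoint. Then $\eta\in\mathcal P_L$ and $D_\lambda\eta=\eta$, so $\mathsf F(\eta)$ is a $\lambda$-breather. Also $\eta\to\eta_v$ as $\lambda\to\infty$. These breathers are therefore dense in $\mathsf F(\mathcal P_L)$.

Suppose one of them satisfied (1.2). By Lemma 6 we may let $t\to0$ on $M\setminus E$, which gives $\mathcal L_Yg_\eta=2g_\eta$. Hence $Y\cdot R(\eta)=-2R(\eta)$, and $R(\eta)$ vanishes at each of its critical points. This contradicts the construction, so the breathers are nontrivial.

Finally, for a prescribed $\lambda>1$, start from $v=0$ and take $\varepsilon$ so small that the dilates of $B_\varepsilon$ are disjoint. The same argument gives a nontrivial $\lambda$-breather. ∎
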